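\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\title{\large\bf Failure of asymptotic completeness and of soliton resolution\\
for the Wave-Schr\"odinger system and the Hartree equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that solitons and modified free waves do not exhaust the asymptotic behaviours of solutions of the Wave-Schr\"odinger system and of the gravitational Hartree equation in space dimension 3. For any $m_0,m_1>0$ we construct a solution with Cauchy data in the Schwartz class which splits into a modified free wave of mass $m_1$ and a homogeneous ball of mass $m_0$ expanding like $t^{2/3}$. That solution satisfies $t\|u(t)\|_\infty\to(2/3)^{1/2}$. It contains no soliton, and it does not scatter for any choice of the phase modification. For the Hartree equation we also show that this decay rate is critical up to a logarithm: any Schwartz solution with $\|u(t)\|_\infty=o(t^{-1}(\ln t)^{-1/2})$ decays like $t^{-3/2}$ and is asymptotic to a modified free wave.
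\end{abstract}

\noindent AMS Classification: Primary 35P25. Secondary 35B40, 35Q40, 35Q55.

\noindent Key words: Long range scattering, asymptotic completeness, soliton resolution, Wave-Schr\"odinger system, Hartree equation.

\section{Introduction}

We investigate the behaviour at large times of large solutions of the system
\begin{equation}\label{sys}
\left\{\begin{array}{l} i\partial_tu=-(1/2)\Delta u+Au\\[2mm]
\kappa\,\partial_t^2A-\Delta A=-|u|^2\end{array}\right.
\end{equation}
in $\R^{3+1}$, with $u$ complex, $A$ real and $\kappa\in\{0,1\}$. For $\kappa=1$ this is the Wave-Schr\"odinger system (WS)$_3$. For $\kappa=0$ it is understood that $A=\Delta^{-1}|u|^2=-(4\pi|x|)^{-1}*|u|^2$, and (\ref{sys}) is the gravitational Hartree (or Schr\"odinger-Newton) equation. The mass $\|u\|_2^2$ and the energy
\[
\int dx\,\big\{(1/2)\big(|\nabla u|^2+\kappa(\partial_tA)^2+|\nabla A|^2\big)+A|u|^2\big\}
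\]
are conserved, and solutions of finite mass and energy exist for all times \cite{Ba,GV0}.

In both cases the interaction is of Coulomb type, so that free waves have to be replaced by modified free waves
\begin{equation}\label{mfw}
MD\exp\big(-i(\ln t)\widetilde A\big)w_+ ,\qquad M=\exp(ix^2/2t),\quad (Df)(x)=(it)^{-3/2}f(x/t),
\end{equation}
where $w_+\in L^2$ and $\widetilde A$ is real and time independent. Solutions with that asymptotic behaviour, namely modified wave operators, were obtained for small $w_+$ by the method of \cite{Oz}. This was done in \cite{GO} for the Hartree equation and in \cite{Sh,GV} for (WS)$_3$, and \cite{GV} allows wave data of any size. A phase-amplitude separation removes the smallness condition on $w_+$ \cite{GVH,GVWS}. Conversely, small localized solutions of the Hartree equation are asymptotic to modified free waves \cite{HN}.

Those works leave open the problem of asymptotic completeness for large data, which is that of finding all possible asymptotic behaviours. One has to take into account the solitons, since the ground state of \cite{Li} yields standing waves for both values of $\kappa$. The natural form of completeness is therefore soliton resolution (see \cite{Ta,So}): every solution should be asymptotically the sum of a modified free wave and of a number of solitons. In particular a smooth localized solution which tends to zero in $L^\infty$ should be asymptotic to a modified free wave. Multisolitons of the Hartree equation have been constructed in \cite{KMR,Wu}.

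In the present paper we prove that this picture is false, even for spherically symmetric data in the Schwartz class. The system (\ref{sys}) has a further scattering channel, described by
\begin{equation}\label{uc}
u_c(t,x)=(2/3)^{1/2}\,t^{-1}\exp\big(ix^2/3t+i\gamma(t)\big)\,\mathbf 1\big(|x|\le r_0t^{2/3}\big),\qquad r_0=(9m_0/8\pi)^{1/3},
\end{equation}
where $\gamma$ is real and $m_0>0$ is arbitrary. Note that $\|u_c(t)\|_2^2=m_0$ for all $t$.

The origin of (\ref{uc}) is classical. If one writes $u=\rho^{1/2}e^{i\varphi}$ and neglects the quantum pressure and the retardation, then $(\rho,\nabla\varphi)$ describes selfgravitating dust. In spherical symmetry each shell of dust follows a radial Kepler orbit, as in the cosmological models of Tolman and Bondi \cite{To,Bo}. Shells of positive energy escape linearly in time, whereas a ball made of shells of zero energy expands like $t^{2/3}$ with density $2/(3t^2)$. Similar solutions of the Vlasov-Poisson system are due to Kurth \cite{Ku}. The earlier work closest to ours is that of Masaki \cite{Ma}, who justified the WKB approximation around an expanding radial dust solution for the semiclassical Hartree equation, on finite time intervals as the Planck constant tends to zero. Here there is no small parameter and the time interval is infinite.

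Components which spread more slowly than free waves are known in linear long range three body problems \cite{Ya} and for time dependent potentials \cite{SW}. They appear as a possibility in general decomposition theorems for nonlinear equations with short range interactions, where they spread at most like $t^{1/2}$ \cite{LS,So}. The exponent $2/3$ is the Coulomb case of the threshold found in \cite{De} for states with zero asymptotic velocity, and it also governs the distances between the parabolic solitons of \cite{KMR,Wu}. A counterexample of a different nature to soliton resolution, where a localized core fails to select a profile, was recently given for the quintic wave equation in \cite{CHS}.

As in \cite{GV}, we solve the Cauchy problem with infinite initial time around an approximate solution $(u_a,A_a)$, and we proceed in two steps.

\medskip\noindent\underline{Step 1}. We take $A_a$ to solve the second equation in (\ref{sys}) exactly and we set $(u,A)=(u_a+v,A_a+B)$. Then
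\begin{equation}\label{vB}
\left\{\begin{array}{l} i\partial_tv=-(1/2)\Delta v+A_av+Bu_a+Bv-R\\[2mm]
\kappa\,\partial_t^2B-\Delta B=-2\re\overline u_av-|v|^2\end{array}\right.
\end{equation}
with remainder
\begin{equation}\label{R}
R=i\partial_tu_a+(1/2)\Delta u_a-A_au_a .
\end{equation}
For $u_a$ of the size of (\ref{uc}), a direct estimate of $v$ in $L^2$ loses a factor $\exp(Ct^{1/3})$. We use instead a modulated energy in the spirit of \cite{Br,Zh}, built on a complex velocity field and on a timelike multiplier for the wave equation. That energy loses only a fixed power of $t$. Thus (\ref{vB}) can be solved if $R$ decays faster than any power. This is done in Section 2.

\medskip\noindent\underline{Step 2}. We construct $(u_a,A_a)$ with such a remainder. The sharp edge of (\ref{uc}) is incompatible with a WKB expansion. We therefore surround the ball by shells whose energy increases from zero in an infinitely flat way. Those shells eventually form the modified free wave, and at each time they smooth out the edge on the scale $t^{2/3}$, up to factors $t^\eps$. The quantum pressure and the retardation then have relative size $t^{-2/3+\eps}$ and can be removed to all orders. This is done in Sections 3 and 4.

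\medskip
We write $\|\cdot\|_r$ for the norm in $L^r(\R^3)$, $\|\cdot\,;H^k\|$ for Sobolev norms, $F$ for the unitary Fourier transform and $\cS$ for the Schwartz space. A solution of (\ref{sys}) in an interval $I$ is called \emph{regular} if $u\in\mathcal C^\infty(I,\cS)$ and, for $\kappa=1$, $A\in\mathcal C^\infty(I,\cS)$. We fix a smooth function $\chi:\R\to[0,1]$, equal to $0$ in $(-\infty,1/2]$ and to $1$ in $[1,\infty)$. Estimates containing $\eps$ hold for every small $\eps>0$, with constants depending on $\eps$. The main result is the following.

\begin{proposition}\label{main}
Let $\kappa\in\{0,1\}$ and let $m_0,m_1>0$. There exist $T\ge1$ and a spherically symmetric regular solution $(u,A)$ of (\ref{sys}) in $[T,\infty)$, of mass $m_0+m_1$, with the following properties.

(1) There exist $w_+\in L^2$ with $\|w_+\|_2^2=m_1$ and real functions $\widetilde A$ and $\gamma$ such that, with $u_c$ defined by (\ref{uc}),
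\begin{equation}\label{asym}
\lim_{t\to\infty}\big\|u(t)-u_c(t)-MD\exp\big(-i(\ln t)\widetilde A\big)w_+\big\|_2=0 .
\end{equation}

(2) $t\,\|u(t)\|_\infty\to(2/3)^{1/2}$ as $t\to\infty$.

(3) The solution has no resolution into solitons and radiation. More precisely, let
\[
u_s(t,x)=\sum_{1\le j\le N}e^{ix\cdot\xi_j(t)}\,Q_j(t,x-x_j(t)),
\]
where $N\ge0$, the $x_j(t),\xi_j(t)\in\R^3$ are arbitrary and the $Q_j(t)$ stay in a compact subset of $L^2$. Let $u_r(t)$ be either $MDe^{iS(t)}w$ or $F^{-1}e^{iS(t)}w$, where $w\in L^2$ and $S(t)$ is any family of real measurable functions. Then
\begin{equation}\label{nores}
\liminf_{t\to\infty}\|u(t)-u_s(t)-u_r(t)\|_2^2\ge m_0 .
\end{equation}
\end{proposition}

In Section 5 we prove that for the Hartree equation, the decay in Part (2) is the fastest one compatible with a failure of scattering, up to a factor $(\ln t)^{1/2}$. That result requires neither smallness nor symmetry. A criterion of a similar type for the Vlasov-Poisson system is given in \cite{Pa}.

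\begin{proposition}\label{crit}
Let $\kappa=0$ and let $u$ be a regular solution of (\ref{sys}) for large $t$, such that $t(\ln t)^{1/2}\|u(t)\|_\infty\to0$ as $t\to\infty$. Then $\|u(t)\|_\infty\le Ct^{-3/2}$, and there exists $w_+\in L^2$ such that the difference between $u(t)$ and (\ref{mfw}), with $\widetilde A=\Delta^{-1}|w_+|^2$, tends to zero in $L^2$.
\end{proposition}

\begin{remark}
All the Cauchy data at time $T$ in Proposition \ref{main} belong to $\cS$, including those of the wave field when $\kappa=1$. The new channel is therefore not due to slowly decaying data or incoming radiation. The total mass is arbitrary, and the fraction of it which goes into that channel is any number in $(0,1)$.
\end{remark}

\begin{remark}
We expect the solutions of Proposition \ref{main} to be unstable. Our result disproves soliton resolution as a statement on all Schwartz data, and a fortiori on all data of finite energy. It does not decide whether resolution holds for generic data.
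\end{remark}

\section{The Cauchy problem at infinity in time}

In this section we solve (\ref{vB}) under general assumptions on $(u_a,A_a)$. They involve a complex vector field $\beta$, which plays the role of $-i\nabla u_a/u_a$. Let $u_a$, $A_a$ (real) and $\beta$ be smooth in $[T_0,\infty)\times\R^3$, $T_0\ge1$, and define
\begin{equation}\label{Phi}
\beta_r=\re\beta,\qquad L=-i\nabla-\beta,\qquad
\Phi=\partial_t\beta+\beta\cdot\nabla\beta-(i/2)\Delta\beta+\nabla A_a .
\end{equation}
We say that $f$ is \emph{negligible} if every Schwartz seminorm of $f(t)$ is $O(t^{-\infty})$, namely $O(t^{-N})$ for all $N$. The assumptions are as follows.

\begin{itemize}
\item[(A1)] $(u_a,A_a)$ satisfies the second equation in (\ref{sys}), with $A_a\in\mathcal C^\infty([T_0,\infty),\cS)$ if $\kappa=1$. The support of $u_a(t)$ lies in $\{|x|\le t/8\}$, and for all $\alpha$
\[
\|u_a\|_2\le C,\quad\|u_a\|_\infty\le Ct^{-1},\quad\|\partial_x^\alpha u_a\|_\infty\le C_\alpha,\quad\|\partial_x^\alpha A_a\|_\infty\le C_\alpha t^2 .
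\]
\item[(A2)] $|\beta|\le C$, $|\beta_r|\le1/2$, $|\nabla\beta|+|\partial_t\beta_r|\le Ct^{-1}$, and $\beta=x/t$ for $t/8\le|x|\le t/4$.
\item[(A3)] $|\Phi|\le Ct^{-5/3}$ for $|x|\le t/4$, and $|\Phi|\le Ct^{-1}$ for $|x|\ge t/4$.
\item[(A4)] $R$ and $Lu_a$ are negligible.
\end{itemize}
None of the constants is assumed to be small. By interpolation $\|u_a\|_3\le Ct^{-1/3}$.

For a solution $(v,B)$ of (\ref{vB}) we set $n=2\re\overline u_av$, $U=\Delta^{-1}n$, $\chi_t(x)=\chi(4|x|/t)$ and
\begin{align}
W&=\int dx\,\big\{(1/2)\big((\partial_tB)^2+|\nabla B|^2\big)+\partial_tB\;\beta_r\cdot\nabla B+nB\big\},\label{W}\\
\cH&=\|Lv\|_2^2+t^{-4/3}\|v\|_2^2+\|\chi_tv\|_2^2+3\|\nabla U\|_2^2+\kappa W,\label{H}
\end{align}
the last term being omitted for $\kappa=0$. Since $|\beta_r|\le1/2$ and $|\int nB|\le\|\nabla U\|_2\|\nabla B\|_2$,
\begin{equation}\label{coer}
W\ge(1/8)\big(\|\partial_tB\|_2^2+\|\nabla B\|_2^2\big)-2\|\nabla U\|_2^2 .
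\end{equation}
Thus $\cH$ controls each of the norms which appear in (\ref{H}).

\begin{lemma}\label{energy}
Assume (A1)--(A4). Let $(u_a+v,A_a+B)$ be a regular solution of (\ref{sys}) in an interval $I\subset[T_0,\infty)$, such that
\begin{equation}\label{boot}
\|v(t);H^2\|\le t^{-2}\qquad\text{for }t\in I .
\end{equation}
Then, with constants independent of $I$ and of the solution,
\begin{gather}
t^{-2/3}\|v;H^1\|+\|\nabla B\|_2+\kappa\|\partial_tB\|_2\le C\cH^{1/2},\label{ctrl}\\
|d\cH/dt|\le Kt^{-1}\cH+C\cH^{1/2}\|R;H^1\| .\label{dH}
\end{gather}
\end{lemma}

\begin{proof}
Let $Z=\cH^{1/2}$. By (\ref{boot}) and the Sobolev inequalities,
\begin{equation}\label{quad}
\||v|^2\|_2+\||v|^2\|_{6/5}\le C\|v\|_2\,\|v;H^2\|\le Ct^{-4/3}Z .
\end{equation}
The estimate of $v$ in (\ref{ctrl}) holds because $\beta$ is bounded. That of $B$ follows from (\ref{coer}) if $\kappa=1$, and from $B=U+\Delta^{-1}|v|^2$, (\ref{quad}) and $L^{6/5}\subset\dot H^{-1}$ if $\kappa=0$. Next $\|Bv;H^1\|\le C\|\nabla B\|_2\|v;H^2\|$, so that $f=Bv-R$ satisfies
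\[
\|f;H^1\|\le CY,\qquad Y\equiv t^{-1}Z+\|R;H^1\| .
\]
We show that the time derivative of each term in (\ref{H}) is $O(ZY)$.

We begin with the first three terms. Let $\cP=i\partial_t+(1/2)\Delta-A_a$, so that $\cP v=Bu_a+f$. For any function $v'$ one has $|(d/dt)\|v'\|_2^2|\le2\|v'\|_2\|\cP v'\|_2$. First
\[
t^{-2/3}\|\cP v\|_2\le t^{-2/3}\big(\|B\|_6\|u_a\|_3+\|f\|_2\big)\le CY .
\]
Since $\chi_tu_a=0$ and since $\beta=x/t$ on the support of $\nabla\chi_t$,
\[
\cP\chi_tv=i\nabla\chi_t\cdot Lv+(1/2)(\Delta\chi_t)v+\chi_tf ,
\]
which is $O(Y)$ in $L^2$. Using $\nabla=i(L+\beta)$, we compute $[\cP,L_j]=-i(\nabla\beta_j)\cdot L-i\Phi_j$, so that
\[
\cP L_jv=-i(\nabla\beta_j)\cdot Lv-i\Phi_jv-i(\partial_jB)u_a+BL_ju_a+L_jf .
\]
This is also $O(Y)$ in $L^2$. In fact $\|\Phi v\|_2\le Ct^{-5/3}\|v\|_2+Ct^{-1}\|\chi_tv\|_2$ by (A3), while $\|\nabla\beta\|_\infty$, $\|u_a\|_\infty$ and $\|Lu_a\|_3$ are $O(t^{-1})$.

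We next consider $U$. The term $Bu_a$ does not contribute to $\partial_tn$ because $B$ is real. Therefore
\[
\partial_tn+\nabla\cdot\im(\overline u_a\nabla v+\overline v\nabla u_a)=2\im(\overline u_af+\overline vR),
\]
or equivalently
\begin{equation}\label{neq}
\partial_tn+\nabla\cdot(\beta_rn)=G\equiv-\nabla\cdot\re(\overline u_aLv+\overline vLu_a)+2\im(\overline u_af+\overline vR).
\end{equation}
We estimate
\[
\|G;\dot H^{-1}\|\le C\big(\|u_a\|_\infty\|Lv\|_2+(\|Lu_a\|_\infty+\|R\|_3)\|v\|_2+\|u_a\|_3\|f\|_2\big)\le CY .
\]
An integration by parts gives
\begin{equation}\label{ibp}
\Big|\int(\beta_r\cdot\nabla U)\Delta U\,dx\Big|\le C\|\nabla\beta_r\|_\infty\|\nabla U\|_2^2 .
\end{equation}
Hence $(1/2)(d/dt)\|\nabla U\|_2^2=-\int(\beta_r\cdot\nabla U)\Delta U-\int UG=O(ZY)$.

Finally let $\kappa=1$ and $B'=\partial_tB+\beta_r\cdot\nabla B$. By (A2) and by (\ref{ibp}) with $B$ in place of $U$, the part of $W$ which is quadratic in $B$ has derivative
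\[
\int B'(\partial_t^2-\Delta)B\,dx+O(t^{-1}Z^2)=-\int B'(n+|v|^2)\,dx+O(t^{-1}Z^2).
\]
By (\ref{neq}), $(d/dt)\int nB=\int nB'+\int GB$. The terms containing $nB'$ cancel, and $dW/dt=O(ZY)$ by (\ref{quad}).
\end{proof}

\begin{proposition}\label{cauchy}
Assume (A1)--(A4). Then there exist $T\ge T_0$ and a regular solution $(u,A)$ of (\ref{sys}) in $[T,\infty)$ such that $u-u_a$ is negligible, and so is $A-A_a$ if $\kappa=1$. That solution is spherically symmetric if $(u_a,A_a)$ is.
\end{proposition}

\begin{proof}
We solve backwards from a finite time and conclude by compactness, as in \cite{Me}. We use the standard local theory. By contraction, (\ref{sys}) is locally well posed for $u\in H^2$, together with $(A,\partial_tA)\in H^2\oplus H^1$ if $\kappa=1$. A solution with data in $\cS$ is regular and can be continued as long as those norms remain bounded.

Let $t_0>T_0$ and let $(u_a+v,A_a+B)$ be the solution which has the same Cauchy data as $(u_a,A_a)$ at $t_0$. Let $I=[t_1,t_0]\subset[T_0,t_0]$ be an interval in which it exists and satisfies (\ref{boot}). All the estimates below hold in $I$, uniformly in $t_0$ and $t_1$. Since $\cH(t_0)=0$, (\ref{dH}) yields
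\[
\cH(t)^{1/2}\le C\int_t^\infty(t'/t)^{K/2}\|R(t');H^1\|\,dt'=O(t^{-\infty}).
\]
Thus $\|v;H^1\|$ and $\|\nabla B\|_2$ are $O(t^{-\infty})$.

Assume that $\|v;H^k\|=O(t^{-\infty})$ for some $k\ge1$. Since $v$ is bounded by (\ref{boot}), the same holds for $\|n+|v|^2;H^k\|$. It then holds for $\|\nabla B;H^k\|$, by the energy inequality if $\kappa=1$ and by elliptic regularity if $\kappa=0$. It also holds for $\|Bu_a;H^{k+1}\|$, by (A1) and $\|B\|_6\le C\|\nabla B\|_2$. For $|\alpha|=k+1$ and $A=A_a+B$,
\[
\|[\partial^\alpha,A]v\|_2\le Ct^2\|v;H^k\|+C\|\nabla B;H^k\|\,\|v;H^{\max(k,2)}\|=O(t^{-\infty}),
\]
where (\ref{boot}) is used if $k=1$. Applying $\partial^\alpha$ to the equation
\begin{equation}\label{veq}
(i\partial_t+(1/2)\Delta-A)v=Bu_a-R
\end{equation}
and integrating from $t_0$, we obtain $\|v;H^{k+1}\|=O(t^{-\infty})$. Hence $v$ and $\nabla B$ are $O(t^{-\infty})$ in every $H^k$, and $\|\partial^\alpha A\|_\infty\le C_\alpha t^2$ for all $\alpha$.

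We next multiply (\ref{veq}) by a monomial $x^\alpha$. The commutator $[\Delta,x^\alpha]$ contains only monomials of lower degree, and $Bu_a-R$ is negligible. An induction on $|\alpha|$, and for fixed $\alpha$ on the number of derivatives, shows that $v$ is negligible. If $\kappa=1$, the same induction applies to the wave equation for $x^\alpha B$, the $L^2$ norm of $x^\alpha B$ being recovered from that of its time derivative. It shows that $B$ and $\partial_tB$ are negligible.

In particular $\|v;H^2\|\le C_0t^{-3}$. Let $T=\max(T_0,2C_0)$. For $t\ge T$ this improves (\ref{boot}) by a factor 2. By continuity, for every $t_0>T$ the solution exists in $[T,t_0]$ and satisfies there all the previous estimates. The equations provide bounds on the time derivatives, and bounded subsets of $\cS$ are relatively compact. By the Ascoli theorem, the solutions converge locally uniformly in time along a sequence $t_0\to\infty$, and the limit has the required properties. Spherical symmetry holds for each $t_0$ by uniqueness and passes to the limit.
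\end{proof}

\section{Construction of the asymptotic flow}

For $u=\rho^{1/2}e^{i\varphi}$ and $b=\nabla\varphi$, the Schr\"odinger equation takes the form
\begin{equation}\label{mad}
\partial_t\rho+\nabla\cdot(\rho b)=0,\qquad\partial_t\varphi+b^2/2+A=Q,
\end{equation}
where $Q=(\Delta g+|\nabla g|^2)/2$ and $g=(\ln\rho)/2$. The flow $X$ of $b$ therefore satisfies $\partial_t^2X=(\nabla Q-\nabla A)(t,X)$. In this section we solve a regularized version of that equation up to $O(t^{-\infty})$. We take $X(t,y)=\lambda(t,y)y$, where the label $y$ ranges over the ball $|y|\le2$ and $\lambda$ is radial in $y$.

We denote by $S^p$ the space of smooth functions $f(t,y)$, defined for $t$ large and $|y|\le2$, such that
\[
|(t\partial_t)^j\partial_y^\alpha f|\le C_{j,\alpha,\eps}\,t^{p+\eps}\qquad\text{for all }j,\ \alpha\text{ and }\eps>0,
\]
and we set $S^{-\infty}=\cap_pS^p$. Clearly $S^pS^q\subset S^{p+q}$.

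Let $\rho_0(y)=c_0\exp(-2/(1-y^2))$ for $|y|<1$ and $\rho_0=0$ otherwise. We determine $c_0>0$ and $s_0\in(0,1)$ by
\[
\int\rho_0\,dy=m\equiv m_0+m_1,\qquad\int_{|y|\le s_0}\rho_0\,dy=m_0 .
\]
The function $\mu(y)=\int_0^1\theta^2\rho_0(\theta y)\,d\theta$ is smooth and positive. The mass in the ball of radius $|y|$ is $4\pi\mu|y|^3$, and $3\mu+y\cdot\nabla\mu=\rho_0$. We define
\[
k(y)=\frac{4\pi}{16^3m}\exp\Big(-\frac1{|y|-s_0}\Big)\ \text{ for }|y|>s_0,\qquad k(y)=0\ \text{ for }|y|\le s_0 ,
\]
so that $(\mu k)^{1/3}|y|\le1/16$. Let $\Lambda(\tau)$ be the increasing solution of $\Lambda'^2=1+2/\Lambda$ with $\Lambda(0)=0$. Then $\Lambda''=-\Lambda^{-2}$, and $\Lambda\sim(9\tau^2/2)^{1/3}$ as $\tau\to0$. The leading term of the flow is
\begin{equation}\label{l0}
\lambda_0=\mu^{1/3}k^{-2/3}\Lambda(kt)\ \text{ for }|y|>s_0,\qquad\lambda_0=(9\mu t^2/2)^{1/3}\ \text{ for }|y|\le s_0 .
\end{equation}
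With a dot denoting $\partial_t$, it satisfies the Kepler equations
\begin{equation}\label{kep}
\ddot\lambda_0=-\mu\lambda_0^{-2},\qquad\dot\lambda_0^2=(\mu k)^{2/3}+2\mu/\lambda_0 .
\end{equation}

\begin{lemma}\label{kepler}
The function $\lambda_0$ is smooth for $t\ge1$, $|y|\le2$, and has the following properties there.

(1) $\ln\lambda_0$ and $\ln\dot\lambda_0$ belong to $S^0$, $\lambda_0^3\ge9\mu t^2/2$ and $2/3\le t\dot\lambda_0/\lambda_0\le1$. As functions of $t$, $\dot\lambda_0$ is decreasing and $t^{1/3}\dot\lambda_0$ is nondecreasing. Both $\dot\lambda_0$ and $\lambda_0/t$ tend to $(\mu k)^{1/3}$ as $t\to\infty$, uniformly in $y$.

(2) $J_0=1+y\cdot\nabla\ln\lambda_0$ satisfies $J_0\ge\rho_0/(3\mu)$, with equality for $|y|\le s_0$. Furthermore $J_0\ge c>0$ and $|t\partial_tJ_0|\le CJ_0$.
\end{lemma}

\begin{proof}
Let $\nu=\tau\Lambda'/\Lambda$ and $\tilde\nu=\tau^2/\Lambda^3$. From $\tau=\int_0^\Lambda(l/(2+l))^{1/2}dl$ we obtain
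\[
\nu=\int_0^1\Big(\frac{\theta(2+\Lambda)}{2+\theta\Lambda}\Big)^{1/2}d\theta,\qquad\tilde\nu=\frac{\nu^2}{2+\Lambda}.
\]
Thus $\nu$ is a smooth function of $\Lambda\in[0,\infty)$ with positive derivative, which increases from $2/3$ to $1$. It follows that $e(\tau)\equiv\nu-2/3$ is comparable with $\min(\tau^{2/3},1)$ and that $|\tilde\nu-2/9|\le Ce$. Moreover
\[
\tau\partial_\tau\nu=\nu-\nu^2-\tilde\nu,\qquad\tau\partial_\tau\tilde\nu=(2-3\nu)\tilde\nu ,
\]
and $(2/3,2/9)$ is a fixed point of that system. Hence $(\tau\partial_\tau)^je$ is a polynomial in $(\nu,\tilde\nu)$ which vanishes at that point, and
\begin{equation}\label{e}
|(\tau\partial_\tau)^je|\le C_j\,e\le C'_j\min(\tau^{2/3},1)\qquad\text{for all }j\ge0 .
\end{equation}

With $h(\tau)=\int_0^\tau e(\tau')\,d\tau'/\tau'\ge0$ we have
\begin{equation}\label{lnl}
\ln\lambda_0=(1/3)\ln(9\mu t^2/2)+h(kt),\qquad t\dot\lambda_0=(2/3+e(kt))\lambda_0 ,
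\end{equation}
and $h(kt)\le C(1+\ln t)$. For $|y|>s_0$, any derivative $(t\partial_t)^j\partial_y^\alpha$ of positive order of $h(kt)$ or $e(kt)$ is a sum of terms $((\tau\partial_\tau)^le)(kt)$ multiplied by products of derivatives of $\ln k$. Those products are $O(k^{-\eps})$. By (\ref{e}) the first factor is both $O((kt)^\eps)$ and $O((kt)^{2/3})$. Such a derivative is therefore $O(t^\eps)$, and it tends to zero as $|y|\downarrow s_0$, locally uniformly in $t$. This proves the smoothness of $\lambda_0$ and the statements on $S^0$. The rest of Part (1) follows from (\ref{kep}), (\ref{lnl}) and the monotonicity of $e$ and $h$.

Finally
\[
J_0=\rho_0/(3\mu)+|y|\,(|y|-s_0)^{-2}e(kt),
\]
where the last term is zero for $|y|\le s_0$. The first term is bounded away from zero for $|y|\le(1+s_0)/2$, and so is the second one for $|y|\ge(1+s_0)/2$. The estimate of $t\partial_tJ_0$ follows from (\ref{e}).
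\end{proof}

We call $\lambda$ \emph{admissible} if $\lambda-\lambda_0$ is a real radial function in $S^0$. For such a $\lambda$ we set $X=\lambda y$ and $J=1+y\cdot\nabla\ln\lambda$. Since $\lambda_0^{-1}\in S^{-2/3}$,
\begin{equation}\label{close}
\lambda/\lambda_0-1\in S^{-2/3},\qquad J-J_0\in S^{-2/3}.
\end{equation}
From now on $t$ is sufficiently large. Then $\ln\lambda$, $J$, $J^{-1}$ and $\ln J$ belong to $S^0$. The map $X(t,\cdot)$ is a diffeomorphism onto a ball, with Jacobian $\lambda^3J$, and $|X|\le t/8$, $|\dot X|\le1/8$. We denote by $\Omega$ the set of points $(t,X(t,y))$, and we write $f\circ X$ for $f(t,X(t,y))$.

We also need classes of functions of $(t,x)$. Let $\sigma=|x|+t^{2/3}$. We say that $f\in E^{p,q}$ in some region if, in that region,
\[
|(t\partial_t)^j\partial_x^\alpha f|\le C_{j,\alpha,\eps}\,t^{p+\eps}\sigma^{q-|\alpha|}\qquad\text{for all }j,\ \alpha\text{ and }\eps>0 .
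\]
Note that $E^{p,q-1}\subset E^{p-2/3,q}$. The chain rule gives
\begin{equation}\label{chain}
\lambda\nabla_x=\nabla_y-J^{-1}(\nabla_y\ln\lambda)\,y\cdot\nabla_y,\qquad
t\partial_t|_x=t\partial_t|_y-J^{-1}(t\dot\lambda/\lambda)\,y\cdot\nabla_y ,
\end{equation}
and $y\cdot\nabla_y=J\,y\cdot\lambda\nabla_x$. Thus $(\lambda\nabla_x,t\partial_t|_x)$ and $(\nabla_y,t\partial_t|_y)$ are linear combinations of each other with coefficients in $S^0$. Furthermore $\sigma\circ X$ is comparable with $\lambda$, as one sees by considering separately $|y|\le s_0$ and $|y|\ge s_0$. Since $\ln\lambda\in S^0$, it follows that
\begin{equation}\label{equiv}
f\in E^{p,q}\text{ in }\Omega\quad\Longleftrightarrow\quad\lambda^{-q}\,f\circ X\in S^p .
\end{equation}

With an admissible $\lambda$ we associate functions $\rho$, $b$, $g$, $Q$ in $\Omega$ by
\begin{gather}
\rho\circ X=\rho_0\lambda^{-3}J^{-1},\qquad b\circ X=\dot X,\qquad g\circ X=g_*-(1/2)\ln(\lambda^3J),\label{fields}\\
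g_*(t,y)=-(1-y^2)^{-1}\chi\big((1-y^2)(\ln t)^2\big),\qquad Q=(\Delta g+|\nabla g|^2)/2 .\label{gstar}
\end{gather}
The function $g_*$ belongs to $S^0$. It differs from $(\ln\rho_0)/2$ by a constant in the region $1-y^2\ge(\ln t)^{-2}$, outside of which $\rho_0$ is $O(t^{-\infty})$. By (\ref{equiv}), $b\in E^{-1,1}$, $g\in E^{0,0}$ and $Q\in E^{0,-2}$. We extend $\rho$ by zero. Then $\rho\in E^{0,-3}$ in the whole space, $\int\rho\,dx=m$, and the first equation in (\ref{mad}) holds exactly.

We next consider the potential. Let $f$ be supported in $|x|\le t/8$. For $|x|\le t/2$, and with $d=|x-x'|$, we define
\begin{align*}
(\cA f)(t,x)&=-\frac1{4\pi}\int_{|x'|\le t/4}d^{-1}f(t-\kappa d,x')\,dx',\\
(\cA_1f)(t,x)&=-\frac1{4\pi}\int_0^1d\theta\,(1-\theta)\int_{|x'|\le t/4}d\;(\partial_t^2f)(t-\theta d,x')\,dx' .
\end{align*}
Only times in $[t/4,t]$ occur in these integrals, and the integrands vanish for $|x'|>t/8$.

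\begin{lemma}\label{pot}
Let $f\in E^{p,-3}$ be supported in $|x|\le t/8$. Then $\nabla\cA f\in E^{p,-2}$ and $\nabla\cA_1f\in E^{p-2,0}$ in the region $|x|\le t/2$. If $\int f\,dx$ is independent of $t$, then $\cA f=\Delta^{-1}f+\kappa\cA_1f$.
\end{lemma}

\begin{proof}
The last statement is Taylor's formula in $d$, where the first order term is proportional to $\int\partial_tf\,dx'=0$. For the other two it suffices to show that, for $l=\pm1$ and uniformly in $\theta\in[0,1]$,
\[
\nabla\int d^{\,l}f(t-\theta d,x')\,dx'\in E^{p,l-1}.
\]
Time derivatives fall on $f$ and each of them gains a factor $t^{-1}$, so we consider only $\partial_x^\alpha$ of the integral, with $|\alpha|\ge1$. Let $\sigma_0$ be the value of $\sigma$ at the point under consideration. We split the integral by means of $\chi(2d/\sigma_0)$.

In the part where $d\le\sigma_0/2$ we take $x-x'$ as integration variable, so that all derivatives fall on the space argument of $f$. There $\sigma(t-\theta d,x')\ge c\sigma_0$, and the contribution is at most $Ct^{p+\eps}\sigma_0^{l+3}\sigma_0^{-3-|\alpha|}$.

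In the part where $d\ge\sigma_0/4$ we keep $x'$ fixed. Each derivative gains a factor $d^{-1}$, since $d\le t$. The contribution is at most $Ct^{p+\eps}\sigma_0^{l-|\alpha|}\int_{|x'|\le t}\sigma^{-3}dx'$, and the last integral is $O(\ln t)$.
\end{proof}

By Newton's theorem, $(\nabla\Delta^{-1}\rho)\circ X=\mu\lambda^{-2}y$. Therefore
\begin{equation}\label{newton}
\ddot X+(\nabla\cA\rho-\nabla Q)\circ X=\cE(\lambda)\,y,\qquad\cE(\lambda)=\ddot\lambda+\mu\lambda^{-2}+\cN(\lambda),
\end{equation}
where the radial function $\cN(\lambda)$ is defined by
\[
\cN(\lambda)\,y=(\kappa\nabla\cA_1\rho-\nabla Q)\circ X .
\]
The division by $y$ preserves $S^p$, since a radial vector field $Z=fy$ satisfies $f(y)=\int_0^1\theta^2(\nabla\cdot Z)(\theta y)\,d\theta$.

\begin{lemma}\label{lin}
$\cE(\lambda_0)\in S^{-2}$. If $\lambda$ is admissible and $\zeta\in S^p$ is real and radial, with $p\le0$, then
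\begin{equation}\label{linear}
\cE(\lambda+\zeta)-\cE(\lambda)-\big(\ddot\zeta-2\mu\lambda_0^{-3}\zeta\big)\in S^{p-8/3}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\nabla Q\in E^{0,-3}\subset E^{-2,0}$, and $\nabla\cA_1\rho\in E^{-2,0}$ by Lemma \ref{pot}. Hence $\cE(\lambda_0)=\cN(\lambda_0)\in S^{-2}$.

Let $\lambda_\theta=\lambda+\theta\zeta$ for $0<\theta\le1$, and use the subscript $\theta$ for the associated quantities. All the previous estimates are uniform in $\theta$. We differentiate $\cE(\lambda_\theta)$ with respect to $\theta$. By (\ref{close}), $\partial_\theta(\mu\lambda_\theta^{-2})=-2\mu\lambda_\theta^{-3}\zeta$ differs from $-2\mu\lambda_0^{-3}\zeta$ by an element of $S^{p-8/3}$.

By (\ref{chain}), $(\nabla Q_\theta)\circ X_\theta$ is the product of $\lambda_\theta^{-3}\in S^{-2}$ by a polynomial in $y$, in $J_\theta^{-1}$ and in the $y$ derivatives of $g_*$ and $\ln\lambda_\theta$. Since $\partial_\theta\ln\lambda_\theta=\zeta/\lambda_\theta\in S^{p-2/3}$, its $\theta$ derivative belongs to $S^{p-8/3}$.

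Finally let $Z_\theta\in E^{p,0}$ be defined by $Z_\theta\circ X_\theta=\zeta y$. Then $\partial_\theta\rho_\theta=-\nabla\cdot(\rho_\theta Z_\theta)\in E^{p,-4}\subset E^{p-2/3,-3}$, and
\[
\partial_\theta\big((\nabla\cA_1\rho_\theta)\circ X_\theta\big)=\big(\nabla\cA_1\partial_\theta\rho_\theta+Z_\theta\cdot\nabla\nabla\cA_1\rho_\theta\big)\circ X_\theta .
\]
By Lemma \ref{pot} the two terms in the bracket belong to $E^{p-8/3,0}$ and to $E^{p-2,-1}\subset E^{p-8/3,0}$. Integration over $\theta$ yields (\ref{linear}).
\end{proof}

\begin{lemma}\label{ode}
Let $p=0$ or $p\le-2/3$, and let $f\in S^{p-2}$ be real and radial. Then the equation $\ddot\zeta-2\mu\lambda_0^{-3}\zeta=f$ has a real radial solution $\zeta\in S^p$.
\end{lemma}

\begin{proof}
By (\ref{kep}), $\dot\lambda_0$ solves the homogeneous equation. Thus, omitting the variable $y$, a solution is
\[
\zeta(t)=-\int_{t_*}^tdt'\int_{t'}^\infty dt''\,\frac{\dot\lambda_0(t)\,\dot\lambda_0(t'')}{\dot\lambda_0(t')^2}\,f(t''),
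\]
where we take $t_*$ finite if $p=0$ and $t_*=\infty$ otherwise. By the monotonicity properties in Lemma \ref{kepler}, the kernel is at most $1$ in the first case (for $t\ge t_*$) and at most $(t'/t)^{1/3}$ in the second one. Since $\ln\dot\lambda_0\in S^0$, its $y$ derivatives satisfy the same bounds up to a factor $C(tt'')^\eps$. In the second case $p+1/3<0$, so that the integral converges. In both cases we obtain $|\partial_y^\alpha\zeta|\le Ct^{p+\eps}$. The same estimates for $t\dot\zeta$ follow by differentiating the formula, and those of higher time derivatives follow from the equation.
\end{proof}

\begin{proposition}\label{flow}
There exists an admissible $\lambda$ such that $\cE(\lambda)\in S^{-\infty}$.
\end{proposition}

\begin{proof}
We construct $\zeta_j\in S^{-2j/3}$, $j\ge0$, such that $\lambda^{(N)}=\lambda_0+\sum_{j<N}\zeta_j$ satisfies $\cE(\lambda^{(N)})\in S^{-2-2N/3}$. This holds for $N=0$ by Lemma \ref{lin}. Given $\lambda^{(N)}$, we obtain $\zeta_N$ from Lemma \ref{ode} with $f=-\cE(\lambda^{(N)})$, and (\ref{linear}) gives the property for $N+1$.

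By the usual Borel argument, if $t_j\to\infty$ fast enough, the locally finite sum $\lambda=\lambda_0+\sum_j\chi(t/t_j)\zeta_j$ satisfies $\lambda-\lambda^{(N)}\in S^{-2N/3}$ for all $N$. Then $\cE(\lambda)\in S^{-2-2N/3}$ for all $N$ by (\ref{linear}).
\end{proof}

\section{Asymptotic functions and proof of the main result}

In this section we define $(u_a,A_a,\beta)$, check the assumptions of Section 2 and prove Proposition \ref{main}. We take $\lambda$ from Proposition \ref{flow} and $\rho,b,g,Q$ from (\ref{fields}) (\ref{gstar}). Let $T_1\ge2$ be such that they are defined for $t\ge T_1/2$, and let $\tilde\rho=\chi(t/T_1)\rho$, extended by zero to earlier times. We set
\begin{equation}\label{Aa}
A_a(t,x)=-\frac1{4\pi}\int|x-x'|^{-1}\tilde\rho(t-\kappa|x-x'|,x')\,dx' .
\end{equation}
For $t\ge4T_1$ we have $\kappa\partial_t^2A_a-\Delta A_a=-\rho$ everywhere, and $A_a=\cA\rho$ for $|x|\le t/2$. If $\kappa=1$, $A_a$ is smooth and supported in $|x|\le t$.

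The radial vector field $b$ is a gradient. We define $\varphi$ in $\Omega$ by $\nabla\varphi=b$ and $\varphi(t,0)=\gamma(t)$, where $\dot\gamma=(Q-A_a)(t,0)$. The function
\begin{equation}\label{Theta}
\Theta=\partial_t\varphi+b^2/2+A_a-Q
\end{equation}
vanishes at $x=0$, and $(\nabla\Theta)\circ X=\cE(\lambda)y$ by (\ref{newton}). Therefore $\Theta$ and all its derivatives are $O(t^{-\infty})$ in $\Omega$. We finally define
\begin{gather}
u_a=a\,e^{i\varphi},\qquad a=\rho^{1/2},\label{ua}\\
\beta=\big(1-\chi(2|x|/t)\big)\big(x/t+\psi\,(b-i\nabla g-x/t)\big),\label{beta}
\end{gather}
where $\psi\circ X=1-\chi(2|y|-2)$. Both $u_a$ and $\psi$ vanish near the boundary of $\Omega$ and are extended by zero. Since $\rho_0^{1/2}$ is smooth, $a\in E^{0,-3/2}$. Furthermore $\psi\in E^{0,0}$, and $\beta=b-i\nabla g$ in a neighborhood of the support of $u_a$.

We shall need to compare $b$ with $x/t$. For $s_0<s<1$, let $\Omega_s$ be the part of $\Omega$ where $|y|\ge s$. There $\lambda$ and $\sigma$ are comparable with $t$. The function $\partial_t(t\dot\lambda-\lambda)=t\ddot\lambda$ differs from $-t\mu\lambda_0^{-2}$ by an element of $S^{-1}$. By integration, $t\dot\lambda-\lambda$ belongs to $S^{2/3}$, and it satisfies the estimates of $S^0$ for $|y|\ge s$. Thus
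\begin{equation}\label{bx}
b-x/t\in E^{-1/3,0}\ \text{ in }\Omega,\qquad b-x/t\in E^{-1,0}\ \text{ in }\Omega_s .
\end{equation}

\begin{proposition}\label{check}
The functions (\ref{Aa}) (\ref{ua}) (\ref{beta}) satisfy (A1)--(A4) for $T_0$ large enough. Furthermore $\|u_a\|_2^2=m$ and $t^2\|u_a\|_\infty^2\to2/3$ as $t\to\infty$.
\end{proposition}

\begin{proof}
\underline{(A1)}. By Lemma \ref{kepler}, $\rho_0\lambda_0^{-3}J_0^{-1}\le3\mu\lambda_0^{-3}\le2/(3t^2)$, with equality for $|y|\le s_0$. By (\ref{close}), $t^2\|\rho\|_\infty\to2/3$. The space derivatives of $u_a$ are bounded because $a$, $b$ and their space derivatives are. In (\ref{Aa}) the space derivatives can be put on $\tilde\rho$, and the integration is restricted to $|x'|\le t/8$. This gives $\|\partial_x^\alpha A_a\|_\infty\le C_\alpha t^2$. The other statements have already been noted.

\underline{(A2)}. The conditions on the values of $\beta$ follow from (\ref{beta}), since $|b|\le1/8$ and $|x|\le t/8$ in $\Omega$ and since $\nabla g\in E^{0,-1}$. For the derivatives we fix $s\in(s_0,1)$ and consider three regions.

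(i) In $\Omega\setminus\Omega_s$ we have $\beta=b-i\nabla g$. The eigenvalues of the symmetric matrix $\nabla b$ are $\partial_t\ln\lambda$ and $\partial_t\ln(\lambda J)$. They are $O(t^{-1})$, with no loss of $t^\eps$, by Lemma \ref{kepler} and (\ref{close}). Hence $(\partial_tb)\circ X=\ddot X-(b\cdot\nabla b)\circ X=O(t^{-1})$, while $\nabla^2g=O(t^{-4/3+\eps})$.

(ii) In the rest of the region $|x|\le t/4$, $\sigma$ is comparable with $t$ and $\beta-x/t\in E^{-1,0}$ by (\ref{bx}). The first derivatives of $\beta-x/t$ are therefore $O(t^{-2+\eps})$.

(iii) For $|x|\ge t/4$, $\beta$ is a smooth compactly supported function of $x/t$.

This proves (A2) in all three regions.

\underline{(A3)}. In region (i) and for $t$ large, $g-\ln a$ is constant. The continuity equation then reads $\partial_tg+b\cdot\nabla g+(\nabla\cdot b)/2=0$. Substituting $\beta=\nabla(\varphi-ig)$ into (\ref{Phi}), we obtain
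\[
\Phi=\nabla\Theta-i\nabla\big(\partial_tg+b\cdot\nabla g+(\nabla\cdot b)/2\big)=\nabla\Theta=O(t^{-\infty}).
\]
In region (ii) we use that $(\partial_t+(x/t)\cdot\nabla)(x/t)=0$ and that $\nabla A_a\in E^{0,-2}$ by Lemma \ref{pot}. This gives $\Phi=O(t^{-2+\eps})$.

In region (iii) it suffices to show that $\nabla A_a=O(t^{-1})$. On the support of the integrand in (\ref{Aa}) we have $|x-x'|\ge t/8$, which settles the case $\kappa=0$. If $\kappa=1$, the retarded time $t'=t-|x-x'|$ satisfies $|t'-\tau|\le|x'|\le t'/8$ on that support, where $\tau=t-|x|$. Thus $t'\ge1$ is comparable with $\tau$, and $\rho\in E^{0,-3}$ yields
\[
|\nabla A_a|\le C\int\big(t^{-2}\tilde\rho+t^{-1}|\partial_t\tilde\rho|\big)(t',x')\,dx'\le C\big(t^{-2}\tau^\eps+t^{-1}\tau^{\eps-1}\big)\le Ct^{-1}.
\]

\underline{(A4)}. Let $j=\nabla a-a\nabla g$. From the continuity equation and (\ref{Theta}) we compute
\[
Lu_a=-ie^{i\varphi}j,\qquad R=e^{i\varphi}\big(-a\Theta+(\nabla\cdot j+j\cdot\nabla g)/2\big).
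\]
By (\ref{chain}) (\ref{fields}), $j\circ X$ is the product of a matrix with entries in $S^0$ by the vector $\nabla\rho_0^{1/2}-\rho_0^{1/2}\nabla g_*$. That vector vanishes unless $0<1-y^2<(\ln t)^{-2}$. In that set, $\rho_0^{1/2}$ and all its derivatives are $O(\exp(-(\ln t)^2/2))$. Hence $j\circ X\in S^{-\infty}$. Since $R$ and $Lu_a$ are supported in $|x|\le t/8$, they are negligible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Propositions \ref{cauchy} and \ref{check} provide a spherically symmetric regular solution such that $u-u_a$ is negligible. Its mass is conserved and is therefore equal to $m$. Part (2) follows from Proposition \ref{check}.

\underline{Part (1)}. It suffices to prove (\ref{asym}) for $u_a$. We write $u_a=u_<+u_>$, according to whether $|y|\le s_0$ or $|y|>s_0$.

For $|y|\le s_0$ we have $\lambda-(9\mu t^2/2)^{1/3}\in S^0$. The support of $u_<$ is thus a ball of radius $r_0t^{2/3}+O(t^\eps)$. In that ball $t^2\rho\to2/3$ uniformly and $b=2x/3t+O(t^{-1+\eps})$, so that $\varphi=\gamma+x^2/3t+O(t^{-1/3+\eps})$. Therefore $\|u_<-u_c\|_2\to0$.

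Let $w=(MD)^{-1}u_>$, namely $w(t,\xi)=(it)^{3/2}e^{-it\xi^2/2}u_>(t,t\xi)$. Then $\|w(t)\|_2^2=m_1$. The map $X/t$ converges uniformly to $X_\infty=(\mu k)^{1/3}y$. For every $s>s_0$ the convergence holds in $\mathcal C^1$ for $|y|\ge s$, since $\partial_t(\lambda/t)$ satisfies the estimates of $S^{-2}$ there. The map $X_\infty$ is a diffeomorphism of $\{s_0<|y|\le2\}$ onto a punctured ball, and it sends $\{s_0<|y|<1\}$ onto a set $\{0<|\xi|<\xi_*\}$. For $|\xi|>\xi_*$, $w(t,\xi)$ vanishes for large $t$. For $0<|\xi|<\xi_*$,
\begin{equation}\label{mod}
|w(t,\xi)|^2\longrightarrow(\rho_0/\det\nabla X_\infty)\big(X_\infty^{-1}(\xi)\big),
\end{equation}
and that limit has integral $m_1$.

We next consider the phase of $w$ for fixed $\xi$, $0<|\xi|<\xi_*$. For large $t$ the point $(t,t\xi)$ stays in some $\Omega_s$. By the homogeneity of $\cA$ and the continuity equation,
\[
(t\partial_t+x\cdot\nabla+1)\cA\rho=\cA(t\partial_t+x\cdot\nabla+3)\rho=\nabla\cdot\cA\big(\rho\,(x-tb)\big).
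\]
The last function belongs to $E^{2/3,-2}$ by (\ref{bx}) and Lemma \ref{pot}. Thus $(d/dt)(tA_a(t,t\xi))=O(t^{-4/3+\eps})$, and there is a real number $\widetilde A(\xi)$ such that
\[
tA_a(t,t\xi)=\widetilde A(\xi)+O(t^{-1/3+\eps}).
\]
We set $\widetilde A=0$ for the other values of $\xi$. By (\ref{Theta}) and (\ref{bx}),
\[
\frac d{dt}\big(\varphi(t,t\xi)-t\xi^2/2\big)=\big(-|b-\xi|^2/2-A_a+Q+\Theta\big)(t,t\xi)=-t^{-1}\widetilde A(\xi)+O(t^{-4/3+\eps}).
\]
Together with (\ref{mod}), this shows that $\exp(i(\ln t)\widetilde A)w(t)$ converges almost everywhere to a function $w_+$ with $\|w_+\|_2^2=m_1=\|w(t)\|_2^2$. The convergence therefore holds in $L^2$, which proves (\ref{asym}).

\underline{Part (3)}. Suppose first that $u_r=MDe^{iS}w$. Let $\Gamma_t$ be the ball $|x|\le r_0t^{2/3}$ from which the balls $|x-x_j(t)|\le t^{1/3}$ have been removed. The norm of $u_s$ in $L^2(\Gamma_t)$ tends to zero by compactness. So do those of $u_r$ and of the modified free wave in (\ref{asym}), since the measure of $\Gamma_t/t$ tends to zero. On the other hand $\|u_c;L^2(\Gamma_t)\|^2\to m_0$. Thus (\ref{nores}) follows from (\ref{asym}).

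Suppose next that $u_r=F^{-1}e^{iS}w$, and let $\Pi_t=F^{-1}\mathbf 1(|\xi|\le t^{-1/4})F$. The functions $|Fu_s(t)|^2$ and $|Fu_r(t)|^2$ are uniformly integrable, so that $\|\Pi_t(u_s+u_r)\|_2\to0$. If the characteristic function in (\ref{uc}) is replaced by a smooth compactly supported function of $x/t^{2/3}$, the gradient of the resulting function is $O(t^{-1/3})$ in $L^2$. By approximation, $\|(1-\Pi_t)u_c\|_2\to0$. By (\ref{asym}), $\langle u,u_c\rangle\to m_0$, and therefore $\langle\Pi_tu,u_c\rangle\to m_0$. The Schwarz inequality gives $\liminf\|\Pi_tu\|_2^2\ge m_0$, which implies (\ref{nores}).
\end{proof}

\section{The critical decay rate for the Hartree equation}

In this section we prove Proposition \ref{crit}, by means of the phase-amplitude separation of \cite{GVH}. The notation is independent of that of Sections 2--4.

\begin{proof}[Proof of Proposition \ref{crit}]
Let $u=MDw$ and $V=\Delta^{-1}|w|^2$. Then
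\begin{equation}\label{weq}
i\partial_tw+(2t^2)^{-1}\Delta w=t^{-1}Vw,\qquad\|w(t)\|_\infty^2=o(t/\ln t),
\end{equation}
and $\|w\|_2$ is constant. We have $\|\nabla V\|_\infty\le C\|w\|_2^{2/3}\|w\|_\infty^{4/3}\le Ct$ and $\|\nabla^2V\|_2\|w\|_\infty\le Ct$. Differentiating (\ref{weq}) once and twice, we obtain $\|\nabla w\|_2\le Ct$ and then
\begin{equation}\label{poly}
\|\nabla^2w(t)\|_2\le C_1t^2 .
\end{equation}

For a large $T$ and for $t\ge T$ we write $w=e^{-i\varphi}a$ and $s=\nabla\varphi$, where $\varphi(T)=0$ and
\begin{equation}\label{aux}
\left\{\begin{array}{l}\partial_t\varphi=(2t^2)^{-1}s^2+t^{-1}V\\[2mm]
\partial_ta=i(2t^2)^{-1}\Delta a+t^{-2}\big(s\cdot\nabla a+(1/2)(\nabla\cdot s)a\big).\end{array}\right.
\end{equation}
Here $V$ is a given smooth function, and $s$ solves the Burgers equation $\partial_ts=t^{-2}s\cdot\nabla s+t^{-1}\nabla V$. Its solution exists in all $H^k$ as long as $z=\|\nabla s\|_\infty$ remains bounded. Integration along the characteristics gives
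\begin{equation}\label{z}
z(t)\le\int_T^t\big(t'^{-2}z^2+t'^{-1}\|\nabla^2V\|_\infty\big)\,dt' ,
\end{equation}
where matrices are measured in operator norm. Energy estimates and the inequality $\|\nabla f\|_4^2\le C\|f\|_\infty\|\nabla^2f\|_2$, applied to $f=a$ and $f=\nabla s$, give
\begin{align*}
\partial_t\|\nabla^2a\|_2&\le Ct^{-2}\big(z\|\nabla^2a\|_2+\|w\|_\infty\|\nabla^3s\|_2\big),\\
\partial_t\|\nabla^3s\|_2&\le Ct^{-2}z\|\nabla^3s\|_2+Ct^{-1}\|w\|_\infty\|\nabla^2a\|_2 .
\end{align*}
Therefore $N=\|\nabla^2a\|_2+t^{-1/2}\|\nabla^3s\|_2$ satisfies
\begin{equation}\label{N}
\partial_tN\le C_2\big(t^{-2}z+t^{-3/2}\|w\|_\infty\big)N
\end{equation}
with an absolute constant $C_2$.

Splitting the singular integral at distances $\ell\le1/2$ and $1$ and using $H^2\subset\mathcal C^{1/2}$, we obtain the standard estimate
\[
\|\nabla^2\Delta^{-1}f\|_\infty\le C\big(\|f\|_1+|\ln\ell|\,\|f\|_\infty+\ell^{1/2}\|f;H^2\|\big).
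\]
We take $f=|a|^2$ and $\ell=t^{-12}$. As long as $N\le t^3$, this gives
\begin{equation}\label{hess}
\|\nabla^2V\|_\infty\le C_3\big(1+\|w\|_\infty^2\ln t\big),
\end{equation}
with $C_3$ independent of $T$.

Let $\eta=\min(1/4,1/(16C_2))$. By (\ref{weq}) we can choose $T\ge2C_1$ such that for $t\ge T$ the right hand side of (\ref{hess}) is at most $\eta t/4$ and $\|w\|_\infty\le\eta t^{1/2}$. As long as $z\le\eta t$ and $N\le t^3$, it follows from (\ref{poly}) (\ref{z}) (\ref{N}) that
\[
z\le\eta t/2,\qquad N\le C_1T^2(t/T)^{1/8}\le t^3/2 .
\]
By continuity these estimates hold for all $t\ge T$.

In particular $\|w\|_\infty=\|a\|_\infty\le Ct^{1/8}$, so that $\|\nabla^2V\|_\infty\le Ct^{1/2}$ by (\ref{hess}). Using $z^2\le\eta tz$ in (\ref{z}), we obtain $z\le Ct^{1/2}$. The coefficient in (\ref{N}) is then integrable, and $a$ is bounded in $H^2$. This proves that $\|u(t)\|_\infty\le Ct^{-3/2}$.

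Now $\nabla V$ is bounded, so that $\|s\|_\infty\le C\ln t$, and $\|\partial_ta\|_2\le Ct^{-3/2}$ by (\ref{aux}). Thus there exists $a_+\in H^2$ with $\|a-a_+\|_2\le Ct^{-1/2}$. Let $\widetilde A=\Delta^{-1}|a_+|^2$. By the Hardy inequality $\|V-\widetilde A\|_\infty\le Ct^{-1/2}$. By (\ref{aux}), $\varphi-(\ln t)\widetilde A$ converges uniformly to a function $\varphi_+$. The result follows with $w_+=e^{-i\varphi_+}a_+$.
\end{proof}

\end{document}
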